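\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Sb}{\overline{S}}

\begin{document}

\title{Slices, iterated logarithms, and the Calabi flow}
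\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we determine the large time behaviour of the Calabi flow, up to a bounded error in the Mabuchi distance, on a compact K\"ahler manifold that degenerates inside a Kuranishi family to a manifold of constant scalar curvature. We also treat degenerations to an extremal manifold that are compatible with its extremal vector field. Every weak Calabi flow follows an explicit curve in a flat subset of the space of K\"ahler potentials, and the orthogonal coordinates of this curve are multiples of $t$, $\log t$, $\log\log t$, and so on. We deduce the exact leading terms of the Mabuchi and Calabi energies in the strictly semistable case, and we construct projective manifolds on which any prescribed number of iterated logarithms occurs. In particular, a divergent Calabi flow need not stay within bounded distance of any geodesic ray.
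\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Calabi introduced his flow as a way of finding canonical metrics in a K\"ahler class \cite{Ca}. It is the gradient flow of the Mabuchi energy, and its fixed points are the K\"ahler metrics of constant scalar curvature (cscK metrics). When the class contains no such metric, Donaldson predicted that the flow should single out a degeneration of the manifold, much as the Yang--Mills flow singles out filtrations of a vector bundle \cite{Do2}. Degenerations correspond to geodesic rays in the space of K\"ahler potentials. This raises the problem of describing the path along which the flow leaves that space: how fast does it go, and how closely does it follow a geodesic?

Streets constructed a weak Calabi flow that exists for all time \cite{St}. Berman, Darvas and Lu showed that a divergent weak flow is weakly asymptotic to a geodesic ray, which may a priori be constant \cite{BDL}. Xia showed that in the geodesically unstable case the flow produces an optimal destabilising ray \cite{Xi}. In the strictly semistable case the speed of the flow tends to zero, and the closest earlier work is that of Chen and Sun \cite{CS}. They proved that a Calabi flow starting near a cscK structure converges at some polynomial rate, modulo diffeomorphisms, to a cscK metric on a possibly different complex manifold. They also proved that it is asymptotic, to leading order, to a smooth geodesic ray.

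In this article, we solve the problem up to a bounded error, and for all initial data, when the degeneration is smooth. The precise hypothesis on a manifold $X$ with K\"ahler class $\alpha$ is Configuration II in \ref{para:configII}. In its main case, it says that $X$ lies in the null cone of the Kuranishi space of a cscK manifold, which is the situation studied by Chen and Sun. Write $d$ for the Mabuchi distance, $\Mc$ for the Mabuchi energy, and $c_t$ for an arbitrary weak Calabi flow in $\alpha$. Our main results under this hypothesis are as follows.
\begin{itemize}
\item[(1)] There are an isometric embedding $\Theta$ of a convex subset of a Euclidean space into the space of K\"ahler potentials, and pairwise orthogonal vectors $\lambda_0,\dots,\lambda_r$, all nonzero except possibly $\lambda_0$, such that
\[
 d\big(c_t,\ \Theta(t\lambda_0+(\log t)\lambda_1+(\log\log t)\lambda_2+\cdots)\big)
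\]
has a finite limit as $t\to\infty$ (Theorem \ref{thm:main}). Here $\lambda_0=0$ exactly when the limit metric is cscK.
\item[(2)] The integer $r$ and the numbers $\|\lambda_k\|$ are invariants of $(X,\alpha)$. The flow stays within bounded distance of a geodesic ray if and only if at most one $\lambda_k$ is nonzero (Corollary \ref{cor:invariance}).
\end{itemize}
When the limit is cscK and $\alpha$ itself contains no cscK metric, we also prove:
\begin{itemize}
\item[(3)] We have $\Mc(c_t)-\inf\Mc\sim\|\lambda_1\|^2/t$, and the speed of the flow is asymptotic to $\|\lambda_1\|/t$. For a smooth flow, this says that the Calabi energy is asymptotic to $\|\lambda_1\|^2/t^2$ (Theorem \ref{thm:energy}).
\item[(4)] The infimum of $\Mc$ on a ball of radius $R$ exceeds $\inf\Mc$ by $e^{-R/\|\lambda_1\|+o(R)}$ (Corollary \ref{cor:balls}).
\end{itemize}
Finally, the expansion in (1) cannot be shortened:
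\begin{itemize}
\item[(5)] Every $r\geq1$ occurs for some projective manifold of dimension $2^r$. In particular, there is a polarised fourfold on which no Calabi flow stays within bounded distance of a geodesic ray (Theorem \ref{thm:examples}).
\end{itemize}

When $\lambda_0=0$, the leading direction $\lambda_1$ is essentially the one found in \cite{CS}. To our knowledge, the lower order terms, the bounded error, and the exact constants in (3) for arbitrary initial data are new. We make no claim about singular degenerations, or about the regularity of weak flows.

Iterated logarithms were discovered in this circle of ideas by Haiden, Katzarkov, Kontsevich and Pandit, for quiver representations \cite{HKKP1} and for the Yang--Mills flow on a Riemann surface \cite{HKKP2}. We use their strategy, which is to build a solution up to an integrable error by passing to logarithmic time and correcting with a Green's operator. Ib\'a\~nez N\'u\~nez defined the corresponding iterated filtrations for general reductive groups, and predicted that they govern the Kempf--Ness flow \cite{IN}. Section \ref{sec:moment} follows these ideas. We give its proofs in full because we need specific decay estimates.

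\subsection{Outline and summary}
Section \ref{sec:prelim} collects what we use about the weak Calabi flow, the scalar curvature as a moment map, and the Kuranishi slice.

Section \ref{sec:approx} concerns Configuration I, in which we are given a smooth path of potentials that solves the Calabi flow equation up to an integrable error. Every weak flow stays at bounded distance from such a path (Lemma \ref{lem:shadow}). Bounded distance alone only controls the energies up to constant factors. In Proposition \ref{prop:transfer} we use the convergence of the distance to recover the exact constants.

Section \ref{sec:moment} is finite-dimensional. We put a null vector of a unitary representation in a normal form, which produces the vectors $\lambda_1,\dots,\lambda_r$. We then write down an approximate moment map flow starting from it (Proposition \ref{prop:finite}).

In Section \ref{sec:configII}, we introduce Configuration II and embed a convex piece of a symmetric space isometrically in the space of K\"ahler potentials. In Section \ref{sec:main}, we carry the path from Section \ref{sec:moment} through this embedding and add a quadratic correction. The result is in Configuration I, and Theorem \ref{thm:main} follows.

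The last two sections give applications. Section \ref{sec:energy} treats the decay of the energies, and Section \ref{sec:ruled} constructs the examples by deforming ruled manifolds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We put $\ell_0(t)=t$ and $\ell_{k+1}(t)=\log\ell_k(t)$. The paths we construct are defined on an interval $[t_0,\infty)$, and we increase $t_0$ whenever convenient. The word `integrable' refers to such an interval. All compact manifolds are connected. Gradients and their inner products are Riemannian.

\subsection{K\"ahler potentials}\label{para:potentials}
Let $X$ be a compact complex manifold with a K\"ahler form $\omega_X$ of class $\alpha$. Let $\Hc$ be the set of smooth real functions $\varphi$ with $\omega_X+\ddb\varphi>0$. We write $S_\varphi$ for the trace of the Ricci form of this metric, $\Sb$ for its average, and $\nu_\varphi$ for the volume form scaled to have mass one. The Mabuchi metric and the Mabuchi energy are given by
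\[
 \|u\|_\varphi^2=\int_X u^2\,\nu_\varphi,\qquad d\Mc_\varphi(u)=-\int_X u\,(S_\varphi-\Sb)\,\nu_\varphi .
\]
The Calabi flow is $\dot\varphi=S_\varphi-\Sb$, and the Calabi energy is $\|S_\varphi-\Sb\|_\varphi^2$.

The path length distance $d$ is a metric on $\Hc$, and smooth solutions of the geodesic equation $\ddot\varphi=\frac12|\nabla\dot\varphi|^2$ minimise length \cite{Ch}. The completion $\Ec$ of $(\Hc,d)$ is a CAT(0) space \cite{CC,Da}. We will use the following properties of complete CAT(0) spaces \cite[Chapters 1, 2]{Ba}. The distance between two constant speed geodesics is a convex function of the parameter, and the distance to a closed convex set is a convex function. The nearest point projection onto such a set is $1$-Lipschitz. If it sends $w$ to $p$, then $d(w,q)^2\geq d(w,p)^2+d(p,q)^2$ for every $q$ in the set.

\subsection{The weak Calabi flow}\label{para:weak}
The functional $\Mc$ extends to a convex lower semicontinuous function $\Ec\to(-\infty,\infty]$ \cite{BB,BDL}. Its gradient flow is a continuous semigroup $(F_t)_{t\geq0}$ on $\Ec$, and an orbit $c_t=F_tc_0$ is called a \emph{weak Calabi flow}. The following facts are in \cite{Ma}, \cite[Section 5.1]{Ba}, \cite{St} and \cite{BDL}; the short time existence in (F4) is in \cite{CH}.
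\begin{itemize}
\item[(F1)] Each $F_t$ is $1$-Lipschitz.
\item[(F2)] If $\Mc(w)<\infty$ and $0\leq s<t$, then
\[
 \tfrac12d(c_t,w)^2-\tfrac12d(c_s,w)^2\leq\int_s^t\big(\Mc(w)-\Mc(c_\tau)\big)\,d\tau .
\]
\item[(F3)] The right metric derivative $v(t)$ of $c_t$, which we call the speed, is finite and nonincreasing for $t>0$. For $0<s<t$ we have
\[
 d(c_s,c_t)\leq\int_s^tv,\qquad \Mc(c_s)-\Mc(c_t)=\int_s^tv^2 .
\]
\item[(F4)] For $\varphi\in\Hc$, the Calabi flow starting at $\varphi$ has a smooth solution on some interval $[0,\epsilon)$. A smooth solution agrees with $F_t\varphi$ for as long as it exists, and then $v^2$ is its Calabi energy.
\end{itemize}

\subsection{Scalar curvature as a moment map}\label{para:DF}
Let $(M,\omega)$ be a compact symplectic manifold, with volume form $\nu$ of mass one. Let $\Jc$ be the space of compatible almost complex structures. It has the complex structure $A\mapsto JA$ on $T_J\Jc$. For a real function $f$, define a vector field $X_f$ by $\iota_{X_f}\omega=\frac12df$, and put
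\[
 P_Jf=-L_{X_f}J\in T_J\Jc .
\]
With this normalisation $JX_f=\frac12\nabla f$, and $L_{JX_f}\omega=\ddb f$ when $J$ is integrable.

Let $S(J)$ be the Hermitian scalar curvature, normalised to agree with \ref{para:potentials} for integrable $J$. Its average $\Sb$ is independent of $J$. By the theorem of Fujiki \cite{Fu} and Donaldson \cite{Do1},
\begin{equation}\label{eq:DF}
 \int_M DS_J(A)\,f\,\nu=-\langle A,JP_Jf\rangle_J ,
\end{equation}
where $\langle\ ,\ \rangle_J$ is a fixed positive multiple of the real $L^2$ inner product. For integrable $J$, the operator $\Lc=P_J^*P_J$ is the real Lichnerowicz operator, which is self-adjoint and elliptic. The derivative of the scalar curvature of $\omega+\ddb u$ at $u=0$ is
\begin{equation}\label{eq:linearisation}
 u\longmapsto-\Lc u+\tfrac12\langle\nabla S(J),\nabla u\rangle .
\end{equation}

\subsection{The Kuranishi slice}\label{para:slice}
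Fix an integrable $J_0\in\Jc$ and write $X_0=(M,J_0)$. Let $K$ be the compact connected group of Hamiltonian isometries of $(X_0,\omega)$, acting on $\Jc$ by push-forward, and let $G$ be its complexification. Through $\xi\mapsto X_\xi$, we identify the Lie algebra $\kf$ of $K$ with the functions of mean zero in $\ker P_{J_0}$. We give $\kf$ the inner product of $L^2(\nu)$. Thus $\ker\Lc=\RR\oplus\kf$.

For $q\geq1$, let $A^q$ be the kernel of the contraction $A^{0,q}(T_{X_0})\to A^{0,q+1}$ with $\omega$. These spaces form a complex under $\bar\partial$, and $A^1$ is identified with $T_{J_0}\Jc$. Put
\[
 V=\{x\in A^1:\ \bar\partial x=0,\ x\perp P_{J_0}f\text{ and }x\perp J_0P_{J_0}f\text{ for all }f\}.
\]
This is a finite-dimensional complex representation of $K$, and hence of $G$. We give it the Hermitian product $(\ ,\ )$ whose real part is $\frac12\langle\ ,\ \rangle_{J_0}$. The long exact sequence associated to the contraction gives a $K$-equivariant exact sequence
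\begin{equation}\label{eq:les}
 V\to H^1(X_0,T_{X_0})\to H^2(X_0,\OO)\to H^2(A^\bullet)\to H^2(X_0,T_{X_0}).
\end{equation}

Kuranishi's construction \cite{Ku}, applied to $A^\bullet$, gives the following; see \cite{FS}, \cite[Section 3]{Sz} and \cite[Section 6]{CS}. There is an open ball $B\subset V$ centred at $0$ and a $K$-equivariant holomorphic map
\[
 B\to\Jc,\qquad x\mapsto J_x,
\]
smooth as a tensor on $B\times M$, which sends $0$ to $J_0$ and whose derivative at $0$ is the inclusion of $V$. The set $Z$ of those $x$ for which $J_x$ is integrable is the zero set of a holomorphic map $B\to H^2(A^\bullet)$.

\section{Approximate flows and Configuration I}\label{sec:approx}

In this section, we show that a single approximate solution of the Calabi flow controls every weak flow.

\subsection{Configuration I}\label{para:configI}
Configuration I consists of a smooth path $(\psi_t)_{t\geq t_0}$ in $\Hc$ whose \emph{defect}
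\[
 \delta(t)=\big\|\dot\psi_t-(S_{\psi_t}-\Sb)\big\|_{\psi_t}
\]
is integrable.

\begin{lem}\label{lem:shadow}
Assume Configuration I, and let $t_0\leq s<t$ and $w\in\Ec$.
\begin{itemize}
\item[(i)] We have $d(\psi_t,F_{t-s}w)\leq d(\psi_s,w)+\int_s^t\delta$.
\item[(ii)] For every weak Calabi flow $c_t$, the distance $d(\psi_t,c_t)$ has a finite limit.
\item[(iii)] If $\Mc(w)<\infty$, then
\[
 \tfrac12d(\psi_t,w)^2-\tfrac12d(\psi_s,w)^2\leq\int_s^t\big(\Mc(w)-\Mc(\psi_\tau)+\delta(\tau)\,d(\psi_\tau,w)\big)\,d\tau .
\]
\end{itemize}
\end{lem}

\begin{proof}
Fix $\tau$. By (F4), as $h\to0^+$ we have
\[
 \psi_{\tau+h}-F_h\psi_\tau=h\big(\dot\psi_\tau-(S_{\psi_\tau}-\Sb)\big)+o(h)
\]
in $C^2$. Measuring the length of the affine segment between these two potentials gives
\begin{equation}\label{eq:step}
 d(\psi_{\tau+h},F_h\psi_\tau)\leq h\delta(\tau)+o(h).
\end{equation}
By \eqref{eq:step} and (F1), the upper right derivative of the continuous function $\tau\mapsto d(\psi_\tau,F_{\tau-s}w)$ is at most $\delta(\tau)$. This proves (i). It follows that the nonnegative function $d(\psi_t,c_t)+\int_t^\infty\delta$ is nonincreasing, which proves (ii).

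For (iii), apply (F2) to the smooth flow $h\mapsto F_h\psi_\tau$ and use \eqref{eq:step}. We find that the upper right derivative of $\frac12d(\psi_\tau,w)^2$ is at most the integrand in (iii), which is continuous.
\end{proof}

\begin{prop}\label{prop:transfer}
Assume Configuration I. Suppose also that $t\delta(t)\to0$ and $t\|\dot\psi_t\|_{\psi_t}\to\sigma$ for some $\sigma\in(0,\infty)$. Then $m=\inf_\Ec\Mc$ is finite, and $t(\Mc(\psi_t)-m)\to\sigma^2$. Moreover, every weak Calabi flow satisfies
\[
 t\big(\Mc(c_t)-m\big)\to\sigma^2\qquad\text{and}\qquad t\,v(t)\to\sigma .
\]
\end{prop}

\begin{proof}
\textbf{Step 1: orders of magnitude.} The hypotheses give
\[
 \tfrac{d}{dt}\Mc(\psi_t)=-(\sigma^2+o(1))\,t^{-2}.
\]
Hence $\Mc(\psi_t)=m+(\sigma^2+o(1))/t$ for some $m\in\RR$. For fixed $w$ we have $d(\psi_t,w)=O(\log t)$, and so $\delta(t)d(\psi_t,w)\to0$. If $\Mc(w)<m$, the right side of Lemma \ref{lem:shadow}(iii) would tend to $-\infty$, which is impossible. Therefore $m=\inf\Mc$.

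By (F2) and the monotonicity of $\Mc(c_t)$,
\[
 t\big(\Mc(c_{2t})-\Mc(\psi_t)\big)\leq\tfrac12d(c_t,\psi_t)^2 .
\]
The right side is bounded, so $\Mc(c_t)-m=O(1/t)$. By (F3), we obtain
\begin{equation}\label{eq:tail}
 \Mc(c_t)-m=\int_t^\infty v^2 .
\end{equation}
Since $v$ is nonincreasing, $v(t)=O(1/t)$.

\textbf{Step 2: a limit in logarithmic time.} Put
\[
 D(\tau,s)=\tfrac12d(c_{e^\tau},\psi_{e^s})^2,\qquad E(\tau)=e^\tau\big(\Mc(c_{e^\tau})-m\big).
\]
By Step 1, for large values of the parameters the curves $c_{e^\tau}$ and $\psi_{e^s}$ are Lipschitz, and $E$ is bounded and Lipschitz. Take any sequence $T_j\to\infty$. After passing to a subsequence, the functions $D(T_j+\tau,T_j+s)$ and $E(T_j+\tau)$ converge locally uniformly to functions $D_\infty$ on $\RR^2$ and $E_\infty$ on $\RR$. The function $E_\infty$ is bounded and Lipschitz. By Lemma \ref{lem:shadow}(ii), $D_\infty(\tau,\tau)$ is a constant $D_0$. For $h>0$, passing to the limit in (F2) and Lemma \ref{lem:shadow}(iii) gives
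\begin{align}
 D_\infty(\tau+h,s)-D_\infty(\tau,s)&\leq\int_\tau^{\tau+h}\big(\sigma^2e^{p-s}-E_\infty(p)\big)\,dp,\label{eq:I}\\
 D_\infty(\tau,s+h)-D_\infty(\tau,s)&\leq\int_s^{s+h}\big(e^{p-\tau}E_\infty(\tau)-\sigma^2\big)\,dp.\label{eq:II}
\end{align}

\textbf{Step 3: the limit is constant.} Put $\beta=E_\infty-\sigma^2$. For small $a>0$, the inequalities \eqref{eq:II} and \eqref{eq:I} give, respectively,
\[
 D_\infty(\tau,\tau+a)-D_0\leq a\beta(\tau)+O(a^2),\qquad
 D_0-D_\infty(\tau,\tau+a)\leq-a\beta(\tau)+O(a^2).
\]
For small $a<0$ the same two bounds hold, with the roles of \eqref{eq:I} and \eqref{eq:II} exchanged. So for $a$ of either sign,
\begin{equation}\label{eq:offdiag}
 D_\infty(\tau,\tau+a)=D_0+a\beta(\tau)+O(a^2).
\end{equation}
On the other hand, adding \eqref{eq:I} and \eqref{eq:II} shows that the upper right derivative of $\tau\mapsto D_\infty(\tau,\tau+a)$ is at most
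\[
 (e^a-1)E_\infty(\tau)+(e^{-a}-1)\sigma^2=a\beta(\tau)+O(a^2).
\]
We integrate from $\tau_1$ to $\tau_2>\tau_1$ and substitute \eqref{eq:offdiag}. This gives
\[
 a\Big(\beta(\tau_2)-\beta(\tau_1)-\int_{\tau_1}^{\tau_2}\beta\Big)\leq O(a^2).
\]
Letting $a\to0$ from both sides, we see that the bracket vanishes. Hence $\beta$ is a multiple of $e^\tau$. It is also bounded on $\RR$, so $\beta=0$. As the sequence $T_j$ was arbitrary, $E(\tau)\to\sigma^2$.

\textbf{Step 4: the speed.} For $q>1$, equation \eqref{eq:tail} now gives $t\int_t^{qt}v^2\to\sigma^2(q-1)/q$. By monotonicity,
\[
 (q-1)t\,v(qt)^2\leq\int_t^{qt}v^2\leq(q-1)t\,v(t)^2 .
\]
So the lower and upper limits of $t^2v(t)^2$ lie between $\sigma^2/q$ and $q\sigma^2$. Now let $q\to1$.
\end{proof}

\section{Moment maps and iterated logarithms}\label{sec:moment}

In this section, $K$ is any compact connected Lie group with an invariant inner product on $\kf$, the group $G$ is its complexification, and $V$ is any finite-dimensional unitary representation of $K$. The inner product need not be rational.

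\subsection{Notation}\label{para:mu}
For $\xi\in\kf$, put $a(\xi)=\exp(i\xi)\in G$. Let $\rho(\xi)$ be the Hermitian operator by which $-i\xi$ acts on $V$, so that $a(\xi)$ acts as $e^{-\rho(\xi)}$. We write $V_c(\xi)$ for the eigenspace of $\rho(\xi)$ with eigenvalue $c$, and $V_{>c}(\xi)$ for the sum of the eigenspaces with larger eigenvalues. The moment map $\mu:V\to\kf$ is defined by
\[
 \langle\mu(x),\xi\rangle=(\rho(\xi)x,x).
\]
A vector $x$ is \emph{null} if $0\in\overline{Gx}$.

\subsection{Critical pairs}\label{para:critical}
By a \emph{critical pair} we mean a nonzero $\lambda\in\kf$ together with $z\in V_{1/2}(\lambda)$ such that $\mu(z)=\lambda$. We attach the following data to a critical pair:
\begin{itemize}
\item the centraliser $K_\lambda$ of $\lambda$, and its complexification $L$, with Lie algebras $\kf_\lambda$ and $\lf$;
\item the identity component $K'$ of the stabiliser of $z$ in $K_\lambda$, with Lie algebra $\kf'$ and complexification $G'$;
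\item the orthogonal complement $V'$ of $\lf z$ in $V_{1/2}(\lambda)$, which is a unitary representation of $K'$.
\end{itemize}
We give $\kf'$ the restricted inner product. For $\xi\in\kf'$ we have $\langle\lambda,\xi\rangle=(\rho(\xi)z,z)=0$. Thus $\lambda$ commutes with $\kf'$ and is orthogonal to it. In particular, $\dim K'<\dim K$.

\begin{lem}\label{lem:onestep}
Let $x\neq0$ be null. Then there is a critical pair $(\lambda,z)$ such that $Gx$ contains a vector $z+n+x_>$, where $n\in V'$ is null for $G'$ and $x_>\in V_{>1/2}(\lambda)$.
\end{lem}

\begin{proof}
We use the stratification of $\PP(V)$ due to Kirwan and Ness \cite[Theorem 6.18]{Ki}, \cite{Ne}. Since $x$ is null, $[x]$ lies in a stratum with nonzero index $\beta\in\kf$. The description of that stratum says the following. The orbit $Gx$ contains a vector $y+x_>$ with $0\neq y\in V_{\|\beta\|^2}(\beta)$ and $x_>\in V_{>\|\beta\|^2}(\beta)$. Moreover, if $L$ is the complexified centraliser of $\beta$, the closure of $L[y]$ contains a point $[z]$ with $\mu(z)=|z|^2\beta$.

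Scale $z$ so that $|z|^2=1/(2\|\beta\|^2)$, and put $\lambda=\mu(z)$. Then $(\lambda,z)$ is a critical pair. The subgroup $\exp(\CC\lambda)$ of $L$ acts on $V_{1/2}(\lambda)$ by all nonzero scalars, so $z\in\overline{Ly}$.

For $\xi,\eta\in\kf_\lambda$, the cross term in $|(\xi+i\eta)z|^2$ is a multiple of $\langle\mu(z),[\xi,\eta]\rangle$. This vanishes because $\lambda$ is central in $\kf_\lambda$. Hence the stabiliser of $z$ in $\lf$ is $\kf'\otimes\CC$. It follows that the $L$-equivariant morphism of smooth varieties
\[
 \pi:L\times^{G'}V'\to V_{1/2}(\lambda),\qquad[l,n]\mapsto l(z+n),
\]
is \'etale at $[1,0]$. Let $U$ be its \'etale locus. The variety $U\cap\pi^{-1}(Ly)$ has dimension $\dim Ly$. So does each $L$-orbit in it, because such an orbit maps onto $Ly$. There are therefore only finitely many of these orbits.

Since $z\in\overline{Ly}$ and $\pi$ is a local analytic isomorphism at $[1,0]$, there is a sequence $n_j\to0$ in $V'$ with $z+n_j\in Ly$. Infinitely many of the points $[1,n_j]$ lie in one $L$-orbit, which means that the corresponding $n_j$ lie in one $G'$-orbit. Let $n$ be one of them. Then $n$ is null for $G'$. To finish, apply to $y+x_>$ an element of $L$ that takes $y$ to $z+n$, and note that $L$ preserves $V_{>1/2}(\lambda)$.
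\end{proof}

\subsection{Normal forms}\label{para:normal}
We define recursively what it means for a vector to be in \emph{normal form with sequence} $(\lambda_1,\dots,\lambda_r)$. The zero vector is in normal form with the empty sequence. For $r\geq1$, we require that
\[
 x=z+n+x_>,
\]
where $(\lambda_1,z)$ is a critical pair, $x_>\in V_{>1/2}(\lambda_1)$, and $n\in V'$ is in normal form for $K'$ with sequence $(\lambda_2,\dots,\lambda_r)$.

By \ref{para:critical}, the $\lambda_k$ are nonzero and pairwise orthogonal, and they commute. A nonzero vector in normal form is null, since $a(s\lambda_1)x\to0$ as $s\to\infty$. Conversely, every null orbit contains a vector in normal form. This follows from Lemma \ref{lem:onestep} by induction on $\dim K$, because $G'$ fixes $z$ and preserves $V_{>1/2}(\lambda_1)$.

\begin{prop}\label{prop:finite}
Let $x=z+n+x_>$ be in normal form with sequence $(\lambda_1,\dots,\lambda_r)$, where $r\geq1$. Then there is a smooth path
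\[
 g(t)=b(t)\,a\Big(\sum_{k=1}^r\ell_k(t)\lambda_k\Big)
\]
in $G$ such that
\begin{itemize}
\item[(i)] $b(t)\to1$ and $t^{1/2}g(t)x\to z$;
\item[(ii)] $\dot gg^{-1}=i\mu(gx)+\varepsilon(t)$, where $\varepsilon(t)\in\gf$ is integrable and $o(1/t)$.
\end{itemize}
In particular, $t\mu(gx)\to\lambda_1$ and $\dot gg^{-1}=O(1/t)$.
\end{prop}

\begin{proof}
We use induction on $r$, and write $\lambda=\lambda_1$. Let $\mu'$ be the moment map of $K'$ on $V'$. If $n\neq0$, let $h(s)\in G'$ be the path that the proposition gives for $n$. If $n=0$, let $h(s)=1$. Put $n(s)=h(s)n$. In both cases,
\[
 n(s)=O(s^{-1/2}),\qquad\dot hh^{-1}=i\mu'(n(s))+\varepsilon'(s)=O(1/s),
\]
with $\varepsilon'$ integrable and $o(1/s)$.

\textbf{Step 1: correcting the moment map.} The group $\exp(\RR\lambda)$ acts on $V_{1/2}(\lambda)$ by unit scalars, so $\mu$ maps this space into $\kf_\lambda$. Let $\mf$ be the orthogonal complement of $\kf'$ in $\kf_\lambda$. For $p\in V'$, write $\mu(p)=\mu'(p)+\mu^\perp(p)$ with $\mu^\perp(p)\in\mf$. Since $p\perp\lf z$, we have $\mu(z+p)=\lambda+\mu(p)$. Define a symmetric operator $\Delta$ on $\kf_\lambda$ by
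\[
 \langle\Delta\xi,\eta\rangle=2\operatorname{Re}(\rho(\xi)z,\rho(\eta)z).
\]
Its kernel is $\kf'$, so it restricts to an automorphism of $\mf$. For small $\zeta\in\mf$ and $p\in V'$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
 \mu\big(a(\zeta)(z+p)\big)=\lambda+\mu'(p)+\mu^\perp(p)-\Delta\zeta+O\big(\|\zeta\|(\|\zeta\|+|p|)\big).
\end{equation}
Now put
\[
 \zeta(s)=\Delta^{-1}\mu^\perp(n(s)),\qquad l(s)=a(\zeta(s))h(s)\in L .
\]
Then $\zeta=O(1/s)$ and $\dot\zeta=O(s^{-2})$, and so $\dot ll^{-1}=\dot hh^{-1}+O(s^{-2})$. The vector
\[
 y(s):=l(s)(z+n)=a(\zeta(s))(z+n(s))
\]
tends to $z$. By \eqref{eq:taylor}, $\mu(y(s))=\lambda+\mu'(n(s))+O(s^{-3/2})$. Therefore
\begin{equation}\label{eq:shifted}
 \dot ll^{-1}+i\lambda=i\mu(y(s))+\varepsilon''(s),
\end{equation}
where $\varepsilon''=\varepsilon'+O(s^{-3/2})$ is integrable and tends to zero.

\textbf{Step 2: changing the time variable.} Put $g(t)=l(\log t)\,a((\log t)\lambda)$. This has the required form, with $b(t)\to1$. The operator norm of $l(s)$ on $V$ grows at most polynomially in $s$. Since $\lambda$ commutes with $L$, there is a $c>0$ such that
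\[
 g(t)x=t^{-1/2}y(\log t)+O(t^{-1/2-c}).
\]
This proves (i), and shows that $\mu(gx)=t^{-1}\mu(y(\log t))+O(t^{-1-c})$. By \eqref{eq:shifted},
\[
 \dot gg^{-1}-i\mu(gx)=t^{-1}\varepsilon''(\log t)+O(t^{-1-c}).
\]
The right side is $o(1/t)$. It is integrable by the substitution $s=\log t$.
\end{proof}

\section{Kuranishi slices and Configuration II}\label{sec:configII}

In this section, we state our hypothesis on $X$. We then relate $G$-orbits in the Kuranishi slice to the space $\Hc$ of potentials on $X$. From now on, $K$, $G$ and $V$ are as in \ref{para:slice}, and we use the notation of \ref{para:mu} for them.

\subsection{Configuration II}\label{para:configII}
We say that $(X,\alpha)$ is in Configuration II when we are given the following.
\begin{itemize}
\item[(a)] A compact K\"ahler manifold $(M,J_0,\omega)$ that is extremal, which means that $\lambda_0:=S(J_0)-\Sb$ lies in $\kf$. Since $K$ preserves $S(J_0)$, the element $\lambda_0$ is central.
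\item[(b)] A vector $x=x_0+x_+$ of $V$, where $x_0\in V_0(\lambda_0)$ is null and $x_+\in V_{>0}(\lambda_0)$.
\item[(c)] An element $g_*\in G$ with $g_*x\in Z$, and a biholomorphism $X\to(M,J_{g_*x})$ under which $\alpha$ corresponds to $[\omega]$.
\end{itemize}
These conditions depend only on the orbit of $x$. So we may and do assume that $x_0$ is in normal form, with sequence $(\lambda_1,\dots,\lambda_r)$.

The vectors $\lambda_0,\dots,\lambda_r$ commute and are pairwise orthogonal. Only the orthogonality to $\lambda_0$ remains to be checked. If $r\geq1$, take $g$ from Proposition \ref{prop:finite} applied to $x_0$. Since $gx_0\in V_0(\lambda_0)$, we have $\langle\mu(gx_0),\lambda_0\rangle=0$. The formula $ka(\xi)\mapsto\langle\xi,\lambda_0\rangle$ defines a homomorphism $G\to\RR$, and by part (ii) of the proposition it is bounded along $g(t)$. Hence $\sum_{k\geq1}\ell_k(t)\langle\lambda_k,\lambda_0\rangle$ is bounded, and every coefficient vanishes.

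\begin{rem}
The main case is that in which $\omega$ is cscK. Then $\lambda_0=0$, and (b) just says that $x$ is null. By the Hilbert--Mumford criterion, a one-parameter subgroup of $G$ then degenerates $X$ smoothly to $X_0$. Conversely, suppose that $\alpha$ is integral and that a sequence of metrics in $\alpha$ converges smoothly, modulo diffeomorphisms, to a cscK metric. Chen and Sun \cite{CS} construct a test configuration for $X$ by placing it in such a null cone. We quote this only to indicate the scope of the hypothesis, and do not use it below.

In general, (b) describes a degeneration in two steps. The extremal vector field degenerates $x$ to $x_0$, and then $x_0$ degenerates to $0$. For a vector bundle, the analogous steps are given by the Harder--Narasimhan and Jordan--H\"older filtrations.
\end{rem}

\subsection{Orbits in the slice}
Put $\Omega=\{g\in G:gx\in B\}$. We give the symmetric space $K\backslash G$ the $G$-invariant metric for which $s\mapsto Ka(s\xi)g$ is a geodesic of speed $\|\xi\|$. The function $|a(s\xi)gx|^2$ is convex in $s$. Hence $K\backslash\Omega$ is convex, and the inclusion $Kg_*\subset\Omega$ is a homotopy equivalence.

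The next lemma is a form of the standard correspondence between complexified orbits and K\"ahler potentials; compare \cite{Do1,CS,Sz}.

\begin{lem}\label{lem:embedding}
Assume Configuration II. Then $gx\in Z$ for all $g\in\Omega$. There are biholomorphisms $f_g:X\to(M,J_{gx})$ and potentials $\Psi(g)\in\Hc$, depending smoothly on $g\in\Omega$, with the following properties.
\begin{itemize}
\item[(i)] We have $f_g^*\omega=\omega_X+\ddb\Psi(g)$, and $\Psi(g)$ depends only on $Kg$.
\item[(ii)] Along a path with $\dot gg^{-1}=\kappa+i\xi$, where $\kappa,\xi\in\kf$, we have
\[
 \tfrac{d}{dt}f_g=(X_\kappa+J_{gx}X_\xi)\circ f_g,\qquad\tfrac{d}{dt}\Psi(g)=\xi\circ f_g .
\]
\item[(iii)] The map $\Psi:K\backslash\Omega\to(\Hc,d)$ preserves distances.
\end{itemize}
\end{lem}

\begin{proof}
The equations of $Z$ pull back to holomorphic functions on the connected open set $\Omega$. They vanish on $Kg_*$, which is totally real of maximal dimension, and so they vanish identically.

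Give $M\times\Omega$ the almost complex structure $J_{gx}\oplus i$. It is integrable, because each $J_{gx}$ is integrable and depends holomorphically on $g$. The group $K$ acts holomorphically by $k(p,g)=(kp,kg)$. Complexifying the infinitesimal action gives an action of $\gf$ by the real holomorphic vector fields
\[
 \big(X_\kappa+J_{gx}X_\xi,\ (\kappa+i\xi)g\big).
\]
These fields span an involutive distribution complementary to the fibres of $M\times\Omega\to\Omega$. Since $M$ is compact, they define a flat connection whose parallel transports are biholomorphisms. Every loop based at $g_*$ is homotopic to a loop in $Kg_*$. There, parallel transport is given by the action of $K$, so the holonomy is trivial.

Let $f_g$ be the biholomorphism in \ref{para:configII}(c) followed by parallel transport from $g_*$ to $g$. Then $f_{kg}=k\circ f_g$, the first formula in (ii) holds, and $f_g^*\omega\in\alpha$. Let $\Psi(g)$ be the potential of $f_g^*\omega$ whose Monge--Amp\`ere energy is zero; this energy is a primitive of the one-form $u\mapsto\int u\,\nu_\varphi$ on $\Hc$. Then (i) holds. By \ref{para:DF},
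\[
 \tfrac{d}{dt}f_g^*\omega=\ddb(\xi\circ f_g).
\]
Both $\frac{d}{dt}\Psi(g)$ and $\xi\circ f_g$ have mean zero for $f_g^*\nu$, so they are equal. This proves (ii).

For (iii), let $\varphi_s=\Psi(a(s\xi)g)$ and $f_s=f_{a(s\xi)g}$. Then $\dot\varphi_s=\xi\circ f_s$, and
\[
 \ddot\varphi_s=\tfrac12|\nabla\xi|^2\circ f_s=\tfrac12|\nabla\dot\varphi_s|^2 .
\]
So $\varphi_s$ is a smooth geodesic of speed $\|\xi\|$, and it minimises length by \ref{para:potentials}.
\end{proof}

\begin{lem}\label{lem:quadratic}
Assume Configuration II, and let $\Lc$ be the Lichnerowicz operator of $J_0$. There is a real quadratic map $u:V\to C^\infty(M)$ such that, uniformly on $M$,
\[
 S(J_y)-\Sb=\lambda_0+\mu(y)+\Lc u(y)+O(|y|^3)\qquad\text{as }y\to0 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:DF} and the definition of $V$, the derivative of $y\mapsto S(J_y)$ vanishes at $0$. Hence $S(J_y)-\Sb=\lambda_0+Q(y)+O(|y|^3)$, where $Q$ is a real quadratic map with values in the smooth functions of mean zero.

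Let $\xi\in\kf$. The map $y\mapsto J_y$ is equivariant and holomorphic, so its derivative at $y$ takes $i\xi y=-\rho(\xi)y$ to $J_yP_{J_y}\xi$. By \eqref{eq:DF}, the derivative of $\int S(J_y)\,\xi\,\nu$ in a direction $p\in V$ is therefore
\[
 \langle p,\rho(\xi)y\rangle_{J_0}+O(|p||y|^2).
\]
It follows that
\[
 \int_M Q(y)\,\xi\,\nu=\tfrac12\langle y,\rho(\xi)y\rangle_{J_0}=\langle\mu(y),\xi\rangle .
\]
Thus $Q(y)-\mu(y)$ is orthogonal to $\ker\Lc=\RR\oplus\kf$. We let $u(y)$ be its image under the Green's operator of $\Lc$.
\end{proof}

\section{Asymptotics of the Calabi flow}\label{sec:main}

In this section, we pass from Configuration II to Configuration I and prove the main theorem.

\subsection{The model curve}\label{para:model}
Assume Configuration II. Let $\af\subset\kf$ be the span of $\lambda_0,\dots,\lambda_r$. On the open convex set of those $\xi\in\af$ with $a(\xi)x\in B$, define
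\[
 \Theta(\xi)=\Psi(a(\xi)).
\]
Since $\af$ is abelian, Lemma \ref{lem:embedding}(iii) gives $d(\Theta(\xi),\Theta(\xi'))=\|\xi-\xi'\|$. We put
\[
 \eta(t)=\sum_{k=0}^r\ell_k(t)\lambda_k=t\lambda_0+(\log t)\lambda_1+(\log\log t)\lambda_2+\cdots .
\]

\begin{prop}\label{prop:IItoI}
Assume Configuration II. Then $\Theta(\eta(t))$ is defined for large $t$, and there is a path $\psi_t$ in Configuration I with $d(\psi_t,\Theta(\eta(t)))\to0$. If $\lambda_0=0$ and $r\geq1$, then also $t\delta(t)\to0$ and $t\|\dot\psi_t\|_{\psi_t}\to\|\lambda_1\|$.
\end{prop}

\begin{proof}
If $x_0\neq0$, let $g$, $b$ and $\varepsilon$ be given by Proposition \ref{prop:finite} for $x_0$. If $x_0=0$, take $g=b=1$ and $\varepsilon=0$. Put
\[
 y(t)=g(t)x_0,\qquad\gamma(t)=a(t\lambda_0)g(t)=b(t)a(\eta(t)).
\]
Then $y=O(t^{-1/2})$ and $\dot y=O(t^{-3/2})$. The operator norm of $g(t)$ grows at most polynomially and $\lambda_0$ is central, so
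\begin{equation}\label{eq:expsmall}
 \gamma(t)x=y(t)+O(e^{-ct})
\end{equation}
for some $c>0$. In particular $\gamma(t)x$ and $a(\eta(t))x$ tend to $0$. Thus $\gamma(t)$ and $a(\eta(t))$ lie in $\Omega$ for large $t$. We have $\dot\gamma\gamma^{-1}=\kappa+i\xi$ with
\[
 \kappa=O(\|\varepsilon\|),\qquad\xi=\lambda_0+\mu(y)+O(\|\varepsilon\|).
\]

Let $u_t=u(y(t))$, with $u$ as in Lemma \ref{lem:quadratic}. In every $C^k$ norm on $M$, we have $u_t=O(1/t)$ and $\dot u_t=O(t^{-2})$. Write $f_t=f_{\gamma(t)}$ and $J(t)=J_{\gamma(t)x}$, so that $J(t)-J_0=O(t^{-1/2})$ in every $C^k$ norm. Define
\[
 \psi_t=\Psi(\gamma(t))+u_t\circ f_t .
\]
The form $\omega_X+\ddb\psi_t$ is the pullback by $f_t$ of the form $\omega+\ddb u_t$ on $(M,J(t))$. So $\psi_t\in\Hc$ for large $t$. Moreover,
\[
 d\big(\psi_t,\Theta(\eta(t))\big)\leq\sup_M|u_t|+d_{K\backslash G}(Kb(t),K)\to0 .
\]

We now compute both sides of the flow equation on $M$, with all errors measured in the supremum norm. By Lemma \ref{lem:embedding}(ii),
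\begin{align}
 \dot\psi_t\circ f_t^{-1}&=\xi+\dot u_t+du_t\big(X_\kappa+J(t)X_\xi\big)\notag\\
 &=\lambda_0+\mu(y)+\tfrac12\langle\nabla\lambda_0,\nabla u_t\rangle+O\big(\|\varepsilon\|+t^{-3/2}\big),\label{eq:velocity}
\end{align}
where the gradients are those of the metric $(J_0,\omega)$.

The function $S_{\psi_t}\circ f_t^{-1}$ is the scalar curvature of $\omega+\ddb u_t$ on $(M,J(t))$. We expand it in $u_t$. The nonlinear terms are $O(t^{-2})$. Replacing the linearisation at $J(t)$ by the one at $J_0$ costs $O(t^{-1/2}\cdot t^{-1})$. By \eqref{eq:linearisation}, \eqref{eq:expsmall} and Lemma \ref{lem:quadratic}, we obtain
\begin{align}
 S_{\psi_t}\circ f_t^{-1}-\Sb&=S(J(t))-\Sb-\Lc u_t+\tfrac12\langle\nabla\lambda_0,\nabla u_t\rangle+O(t^{-3/2})\notag\\
 &=\lambda_0+\mu(y)+\tfrac12\langle\nabla\lambda_0,\nabla u_t\rangle+O(t^{-3/2}).\label{eq:curvature}
\end{align}
Subtracting \eqref{eq:curvature} from \eqref{eq:velocity} gives $\delta(t)=O(\|\varepsilon(t)\|+t^{-3/2})$. This is integrable and $o(1/t)$.

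Finally, suppose $\lambda_0=0$ and $r\geq1$. By \eqref{eq:velocity}, the function $t\dot\psi_t\circ f_t^{-1}$ converges uniformly to $\lambda_1$. The normalised volume form of $\omega+\ddb u_t$ converges to $\nu$. Hence $t\|\dot\psi_t\|_{\psi_t}\to\|\lambda_1\|$.
\end{proof}

\begin{thm}\label{thm:main}
Assume Configuration II. Then for every weak Calabi flow $c_t$ in the class $\alpha$, the distance
\[
 d\Big(c_t,\ \Theta\big(t\lambda_0+(\log t)\lambda_1+\cdots+\ell_r(t)\lambda_r\big)\Big)
\]
has a finite limit as $t\to\infty$. In particular,
\[
 d(c_0,c_t)=\begin{cases}\|\lambda_0\|\,t+O(1)&\text{if }\lambda_0\neq0,\\
 \|\lambda_1\|\log t+O(1)&\text{if }\lambda_0=0\text{ and }r\geq1.\end{cases}
\]
\end{thm}

\begin{proof}
The first assertion follows from Proposition \ref{prop:IItoI} and Lemma \ref{lem:shadow}(ii). It gives $d(c_0,c_t)=\|\eta(t)\|+O(1)$. The second assertion follows, because the $\lambda_k$ are orthogonal and $\ell_{k+1}^2=o(\ell_k)$.
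\end{proof}

We made several choices in constructing the $\lambda_k$. The theorem shows that their lengths do not depend on those choices.

\begin{cor}\label{cor:invariance}
Assume Configuration II.
\begin{itemize}
\item[(i)] The integer $r$ and the numbers $\|\lambda_0\|,\dots,\|\lambda_r\|$ depend only on $(X,\alpha)$.
\item[(ii)] A weak Calabi flow lies in a bounded neighbourhood of some geodesic ray of $\Ec$, possibly constant, if and only if $\dim\af\leq1$.
\end{itemize}
\end{cor}

\begin{proof}
Take $N\geq r$ and put $\lambda_k=0$ for $k>r$. Let $C\subset\RR^{N+1}$ be the convex hull of the curve $(\ell_0(t),\dots,\ell_N(t))$, $t\geq t_0$. No nonzero linear functional is bounded on this curve. So the symmetric convex set $C-C$ lies in no half-space, and
\begin{equation}\label{eq:hull}
 C-C=\RR^{N+1}.
\end{equation}
For large $t_0$, the map $\theta(p)=\Theta(\sum p_k\lambda_k)$ is defined on $C$. It takes segments to constant speed geodesics.

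(i) Suppose $\tilde\theta$ and $\tilde\lambda_k$ come from a second instance of Configuration II for $(X,\alpha)$. Choose $N$ and $t_0$ large enough for both. The function $d(\theta(p),\tilde\theta(p))$ is convex on $C$. By Theorem \ref{thm:main} it is bounded on the curve, and so it is bounded on $C$. By \eqref{eq:hull}, the seminorms $\|\sum p_k\lambda_k\|$ and $\|\sum p_k\tilde\lambda_k\|$ differ by a bounded amount on all of $\RR^{N+1}$. Being homogeneous, they are equal.

(ii) If $\dim\af\leq1$, then $\Theta(\eta(t))$ traces out a geodesic ray or is constant. Conversely, suppose the flow stays near a ray. The distance to the ray is convex, so it is bounded on $\theta(C)$. Projection to the ray then preserves distances in $\theta(C)$ up to a fixed additive error.

Suppose $\dim\af\geq2$, and let $R>0$. By \eqref{eq:hull}, the image of $C$ in $\af$ contains two segments of length $2R$ with orthogonal directions. The midpoints of pairs of points, one from each segment, fill a square of side $R$. Three vertices of this square have mutual distances $R$, $R$ and $\sqrt2R$. But for three points of a ray, one of the distances is the sum of the other two. This is a contradiction for large $R$.
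\end{proof}

\section{Applications: decay of the energies}\label{sec:energy}

In this section, we assume Configuration II with $\omega$ of constant scalar curvature, and we assume that $\alpha$ contains no cscK metric. Thus $\lambda_0=0$ and $x\neq0$, so that $r\geq1$. That $\Mc$ is bounded below in this situation is known; see \cite{To}. We determine how its infimum is approached.

\begin{thm}\label{thm:energy}
The infimum $m$ of $\Mc$ is finite, and every weak Calabi flow satisfies
\[
 \lim_{t\to\infty}t\big(\Mc(c_t)-m\big)=\|\lambda_1\|^2,\qquad\lim_{t\to\infty}t\,v(t)=\|\lambda_1\| .
\]
In particular, every smooth Calabi flow that exists for all time satisfies
\[
 \lim_{t\to\infty}t^2\int_X(S_{c_t}-\Sb)^2\,\nu_{c_t}=\|\lambda_1\|^2 .
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:IItoI}, the hypotheses of Proposition \ref{prop:transfer} hold with $\sigma=\|\lambda_1\|$. The last assertion follows from (F4).
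\end{proof}

The number $\|\lambda_1\|$ can also be read off from $\Mc$ without reference to the flow.

\begin{cor}\label{cor:balls}
For $o\in\Ec$, let $m(R)$ be the infimum of $\Mc$ on the closed ball of radius $R$ about $o$. Then
\[
 \lim_{R\to\infty}\frac1R\log\big(m(R)-m\big)=-\frac1{\|\lambda_1\|}.
\]
\end{cor}

\begin{proof}
Put $\sigma=\|\lambda_1\|$, and let $\psi_t$ be as in Proposition \ref{prop:IItoI}. Since $x\in V_{>0}(\lambda_1)$, the unit speed geodesic ray
\[
 p(s)=\Theta\big(\eta(t_0)+s\lambda_1/\sigma\big),\qquad s\geq0,
\]
is defined. The assertion does not depend on $o$, so we take $o=p(0)$. We have
\[
 d(o,\psi_t)=\sigma\log t+O(1),\qquad d\big(\psi_t,p(\sigma\log t)\big)=O(\log\log t).
\]
Since $\Mc(\psi_t)-m=O(1/t)$, the first estimate gives $m(R)-m=O(e^{-R/\sigma})$.

For the lower bound, fix $\epsilon>0$, and put $s=(1+\epsilon)R$ and $T=e^{s/\sigma}$. Suppose that some $w$ satisfies $d(o,w)\leq R$ and $\Mc(w)-m\leq1/T$. Let $p(s_0)$ be the projection of $w$ to the ray, and let $d_0=d(w,p(s_0))$. Then $s_0\leq R$ and $d_0\leq R$. Put $t_1=\max(t_0,e^{s_0/\sigma})$, so that $t_1\leq T$ for large $R$.

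By (F2), we have $d(F_Tw,w)\leq\sqrt2$. Lemma \ref{lem:shadow}(i) then gives
\[
 d(\psi_{t_1+T},w)\leq d(\psi_{t_1},w)+O(1).
\]
Hence $d(p(s),w)\leq d_0+O(\log R)$. On the other hand,
\[
 d(p(s),w)^2\geq d_0^2+(s-s_0)^2\geq d_0^2+\epsilon^2R^2 .
\]
Together these give $\epsilon^2R^2=O(R\log R)$, with a constant independent of $w$. This fails for large $R$. So $m(R)-m\geq e^{-(1+\epsilon)R/\sigma}$ for all large $R$.
\end{proof}

\section{Applications: ruled manifolds}\label{sec:ruled}

In this section, we show that every value of $r$ occurs. The examples are built from directed graphs. Graphs with iterated weight filtrations of arbitrary depth were found in \cite{HKKP1}, and we use a doubling construction of the same kind.

\subsection{A sequence of graphs}
Let $\Gamma_0$ have one vertex and no arrows. Given $\Gamma_{r-1}$, let $\Gamma_r$ have two vertices $j^+,j^-$ for each vertex $j$ of $\Gamma_{r-1}$. Its arrows are
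\begin{itemize}
\item an arrow $j^+\to j^-$ for each vertex $j$ of $\Gamma_{r-1}$;
\item an arrow $j^+\to k^-$ for each arrow $j\to k$ of $\Gamma_{r-1}$.
\end{itemize}
The vertex set $I_r$ of $\Gamma_r$ has $2^r$ elements, and $\Gamma_r$ has no loops or multiple arrows.

\begin{lem}\label{lem:graph}
Let $K$ be a compact torus with Lie algebra $\{\xi\in\RR^{I_r}:\sum\xi_j=0\}$, whose inner product is $c$ times the standard one for some $c>0$. Let $V$ be a unitary representation of $K$. Suppose that for each arrow $j\to k$ of $\Gamma_r$ there is a unit vector $e_{jk}\in V$ with $\rho(\xi)e_{jk}=(\xi_j-\xi_k)e_{jk}$ for all $\xi$. Then $V$ contains a vector in normal form whose sequence has length $r$.
\end{lem}

\begin{proof}
For $r=0$ take the zero vector. For $r\geq1$, let $\lambda$ have the entry $\frac14$ at every $j^+$ and the entry $-\frac14$ at every $j^-$. Then all the given unit vectors lie in $V_{1/2}(\lambda)$. They are mutually orthogonal, because their weights are distinct. Put
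\[
 z=\frac{\sqrt c}{2}\sum_{j\in I_{r-1}}e_{j^+j^-}.
\]
Then $\langle\mu(z),\xi\rangle=\frac c4\sum_j(\xi_{j^+}-\xi_{j^-})=\langle\lambda,\xi\rangle$, so $(\lambda,z)$ is a critical pair.

The Lie algebra $\kf'$ is cut out by the equations $\xi_{j^+}=\xi_{j^-}$. It is thus the space of vectors of sum zero in $\RR^{I_{r-1}}$, with $2c$ times the standard inner product. For each arrow $j\to k$ of $\Gamma_{r-1}$, the vector $e_{j^+k^-}$ lies in $V'$ and has weight $\xi_j-\xi_k$ for $K'$. By induction, $V'$ contains a vector $n$ in normal form with a sequence of length $r-1$. Then $z+n$ is as required.
\end{proof}

\begin{thm}\label{thm:examples}
For every $r\geq1$, there is a projective manifold $X$ of dimension $2^r$ with an integral K\"ahler class $\alpha$ that is in Configuration II, with $\lambda_0=0$ and with a sequence $(\lambda_1,\dots,\lambda_r)$ of length $r$. If $r\geq2$, then every weak Calabi flow in $\alpha$ diverges, and none of them lies in a bounded neighbourhood of a geodesic ray.
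\end{thm}

\begin{proof}
Let $\Sigma$ be a smooth projective curve of genus at least $2$. Choose pairwise non-isomorphic line bundles $L_j$ of degree zero on $\Sigma$, indexed by $j\in I_r$. Put $E=\bigoplus L_j$ and $X_0=\PP(E)$. Each $L_j$ has a flat unitary connection. So $X_0$ has a K\"ahler form $\omega$ that is locally the product of a hyperbolic metric and a Fubini--Study metric. This metric is cscK, and we scale the two factors so that $[\omega]$ is integral.

The derived push-forward to $\Sigma$ of the relative tangent bundle is the bundle $\operatorname{End}_0E$ of traceless endomorphisms. Since $H^0(\Sigma,T_\Sigma)=0$, the Leray spectral sequence gives
\[
 H^0(T_{X_0})=H^0(\operatorname{End}_0E),\qquad H^1(\operatorname{End}_0E)\subset H^1(T_{X_0}),
\]
and also $H^2(T_{X_0})=H^2(\OO_{X_0})=0$.

The first equality shows that $K$ is the compact diagonal torus modulo scalars. Its Lie algebra is the space of vectors of sum zero in $\RR^{I_r}$. The $L^2$ inner product on it can be computed on a single fibre. It is therefore invariant under permutations of $I_r$, and so it is a multiple of the standard one.

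By \eqref{eq:les}, we have $H^2(A^\bullet)=0$, so that $Z=B$. The same sequence shows that $V$ surjects equivariantly onto $H^1(T_{X_0})$. For $j\neq k$, Riemann--Roch gives $H^1(\Sigma,L_j\otimes L_k^{-1})\neq0$. Hence every $\xi_j-\xi_k$ with $j\neq k$ is a weight of $V$.

By Lemma \ref{lem:graph}, there is a vector $x\in V$ in normal form with a sequence of length $r$. It is null, so $g_*x\in B=Z$ for some $g_*\in G$. Let $X=(M,J_{g_*x})$ and $\alpha=[\omega]$. Then $(X,\alpha)$ is in Configuration II, and $X$ is projective by Kodaira's embedding theorem. The last assertion follows from Theorem \ref{thm:main} and Corollary \ref{cor:invariance}(ii).
\end{proof}

\end{document}
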